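\documentclass[11pt,leqno]{amsart}

\usepackage{amssymb}
\newtheorem{thm}{\bf Theorem}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}

\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Commutators in profinite groups]{Commutators of finite order in profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a profinite group in which every commutator has finite order. We prove that $G$ satisfies a law $[x,y]^e=1$. It follows that $G'$ has finite exponent if $G$ is finitely generated, or if the elements of finite order have positive measure in $G'$.
\end{abstract}

\maketitle

\section{Introduction}
The structure of a profinite group whose elements all have finite order is by now well understood. Only finitely many primes occur in such a group (Herfort \cite{he}), it has a finite series with pro-$p$ or semisimple factors (Wilson \cite{wi}), and it is locally finite (Zelmanov \cite{z92}). The remaining question, whether the orders of the elements must be bounded, goes back to Kaplansky and is recorded in \cite[(28.23)]{hr}. It has just been answered affirmatively by Peng and Yang \cite{py}.

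Much less is known when the hypothesis is imposed only on the commutators $[x,y]=x^{-1}y^{-1}xy$. Shumyatsky proved that a residually finite group satisfying $[x,y]^{p^k}=1$ has locally finite derived subgroup \cite{sh99}, and treated finitely generated profinite groups under additional assumptions \cite{sh01}. Detomi, Morigi and Shumyatsky \cite{dms} showed that the derived subgroup $G'$ of a profinite group $G$ is locally finite provided that all pronilpotent subgroups generated by commutators are periodic; see \cite{ks} for multilinear commutator words. That hypothesis concerns infinite products of commutators as well as the commutators themselves. Here and below, subgroups of a profinite group are closed and generation is topological, unless the word ``abstract'' is used.

The main result of this paper solves Kaplansky's problem for commutators, with no assumption on their products.

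\begin{thm}\label{main}
Let $G$ be a profinite group in which every commutator has finite order. Then there is a positive integer $e$ such that $[x,y]^e=1$ for all $x,y\in G$. Moreover, for each $k$ the subgroups generated by $k$ commutators are finite of bounded order.
\end{thm}

A category argument gives $[x,y]^m=1$ only for $x$ and $y$ in two cosets of an open subgroup, and by itself this says little about other commutators. For example, in the extension of $\mathbb Z_2^4$ by the quaternion group $\langle i,j\rangle$ acting faithfully, $[x,y]^2=1$ on the cosets of $i$ and $j$, although there are commutators of infinite order.

\begin{cor}\label{cor}
Let $G$ be a profinite group in which every commutator has finite order.
\begin{enumerate}
\item For each $d$, the derived subgroups of the $d$-generator subgroups of $G$ have bounded exponent. In particular, if $G$ is finitely generated, then $G'$ has finite exponent.
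\item If $H\leq G$ and the elements of finite order have positive Haar measure in $H$, then $H$ has finite exponent.
\end{enumerate}
\end{cor}

Part (2) contains the theorem of Peng and Yang, which is not used in the proof. It also yields the theorem of \cite{dms}, with finite exponent in place of local finiteness.

We do not settle whether the closed subgroup $G'$ is always periodic when $G$ is not finitely generated. Theorem \ref{main} does turn this into a question about finite $p$-groups.

\begin{cor}\label{equiv}
The following statements are equivalent.
\begin{enumerate}
\item Whenever all commutators of a profinite group $G$ have finite order, $G'$ is periodic.
\item For each prime power $q=p^k$, the derived subgroups of the finite $p$-groups satisfying $[x,y]^q=1$ have bounded exponent.
\end{enumerate}
\end{cor}

The heart of the paper is Section \ref{prop}, on pro-$p$ groups. Several ideas there are taken from \cite[Section 2]{py}: perturbing a generic tuple and differentiating its relations on abelian sections, minimizing the class of a nilpotent centralizer, and passing to a finitely generated subgroup of a Cartesian power. For commutators the perturbations no longer fill a section, and the argument of \cite{py} for the nilpotency of centralizers does not apply. We construct smaller nilpotent groups instead, and use five of them at once to produce an element that acts as a sandwich in the sense of Kostrikin. The theorem of Kostrikin and Zelmanov on sandwiches then replaces the analysis of simple Lie algebras carried out in \cite{py}. Section \ref{length} reduces the general case to pro-$p$ groups by methods of Hall and Higman \cite{hh}.

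\section{Preliminary lemmas}
Let $\T$ denote the class of profinite groups in which every commutator has finite order. It is closed under subgroups and quotients. We write $D(G)$ for the abstract subgroup generated by the commutators of $G$, which is dense in $G'$, and $\pi(G)$ for the set of primes dividing the orders of the finite quotients of $G$. A \emph{semisimple} group is a Cartesian product of non-abelian finite simple groups.

For a pro-$p$ group $S$, let $S=S_{(1)}\geq S_{(2)}\geq\cdots$ be the Zassenhaus series, and let $L_p(S)$ be the Lie subalgebra of $\bigoplus S_{(i)}/S_{(i+1)}$ generated by $S/S_{(2)}$. A \emph{coset identity} is an identity $w(g_1h_1,\dots,g_rh_r)=1$, where $w$ is a non-trivial word, the $g_i$ are fixed, and the $h_i$ range over an open subgroup. An element $e$ of a Lie algebra $L$ is a \emph{sandwich} if $[L,e,e]=0$ and $[L,e,L,e]=0$. We need the following results.

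\begin{enumerate}
\item[(A)] If $x\in S_{(i)}$ has finite order, then $xS_{(i+1)}$ is ad-nilpotent. If $S$ is finitely generated and $L_p(S)$ is nilpotent, then $S$ is $p$-adic analytic (Lazard; see \cite{ddms}).
\item[(B)] If $S$ satisfies a coset identity, then $L_p(S)$ satisfies a polynomial identity \cite{wz}. If in addition $S$ is $p$-adic analytic, then $S$ is soluble \cite[Section 8]{bg}.
\item[(C)] A Lie algebra with a polynomial identity is nilpotent if it is generated by finitely many elements, all commutators in which are ad-nilpotent \cite{z17}.
\item[(D)] A Lie algebra over a field, generated by $d$ sandwiches, is nilpotent \cite{kz}. Applying this to the universal such algebra over $\mathbb F_p$ bounds the class in terms of $d$ and $p$.
\end{enumerate}

Every infinite finitely generated pro-$p$ group has a just-infinite quotient, and a soluble just-infinite group is virtually abelian. We also use repeatedly the following consequence of Baire's theorem. Let $f_1,\dots,f_s$ be continuous maps from a non-empty open subset of $G^r$ to a profinite group, such that $\langle f_1(\omega),\dots,f_s(\omega)\rangle$ is finite for each $\omega$. Then these subgroups have bounded order as $\omega$ ranges over a suitable product of cosets of an open normal subgroup of $G$. Indeed, for each $N$ the condition that the order is at most $N$ is closed.

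Abelian normal subgroups and sections are written additively, with the group acting on the right by conjugation. Let $V$ be an abelian normal subgroup and $h$ a word, possibly with constants. Multiplying the value of a variable $x$ on the right by $v\in V$ multiplies the value of $h$ on the right by $v\,\partial_xh$. Here $\partial_x$ is the Fox derivative, determined by $\partial_xx=1$ and $\partial_x(hh')=(\partial_xh)h'+\partial_xh'$. If several variables are changed, the contributions add. For $c=[a,b]$ we have
\begin{equation}\label{fox}
\partial_ac=b-c,\qquad \partial_bc=1-ac,\qquad ac=a^b.
\end{equation}

\begin{lem}\label{norm}
Let $V$ be an abelian normal subgroup of a group, and let $c=[a,b]$. If $[av,bv']^m=1$ for all $v,v'\in V$, then $1+c+\dots+c^{m-1}$ annihilates $[V,\langle a,b\rangle]$.
\end{lem}
\begin{proof}
Put $\nu=1+c+\dots+c^{m-1}$. Since $(cv)^m=c^m\cdot v\nu$, formula (\ref{fox}) shows that $\nu$ annihilates $V(b-c)$ and $V(ac-1)$. It also annihilates $V(c-1)$. These three subgroups generate $V(a-1)+V(b-1)$.
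\end{proof}

\begin{lem}\label{virtab}
A virtually abelian group $K\in\T$ generated by finitely many elements of finite order is finite.
\end{lem}
\begin{proof}
Let $V$ be an open normal abelian subgroup. For $g\in K$ the subgroup $[V,g]$ consists of commutators and is finitely generated, so it is finite. Hence $[V,K]$ is finite. Modulo $[V,K]$ the centre is open, so $K'$ is finite by Schur's theorem. Finally, $K/K'$ is finite.
\end{proof}

The next lemma is a standard application of Zelmanov's theorem; compare \cite{sh99,sh01}.

\begin{lem}\label{lfp}
If $G\in\T$ is a pro-$p$ group, then $D(G)$ is locally finite.
\end{lem}
\begin{proof}
Suppose that finitely many commutators generate an infinite subgroup, and let $K$ be a just-infinite quotient of it. The generators of $K$ and all group commutators in them have finite order. By Baire's theorem $K$ satisfies a coset identity. By (A), (B) and (C), the algebra $L_p(K)$ is nilpotent and $K$ is analytic and soluble. So $K$ is virtually abelian, contrary to Lemma \ref{virtab}.
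\end{proof}

Say that $G$ has \emph{property} (U) if, for all $k$ and $n$, the subgroups generated by $k$ elements of $D(G)$ of order dividing $n$ are finite of bounded order.

\begin{lem}\label{thirteen}
Let $G\in\T$. There is $n$ such that every commutator is a product of $13$ commutators of order dividing $n$. Consequently, if $G$ has property {\rm(U)}, then the conclusion of Theorem \ref{main} holds for $G$.
\end{lem}
\begin{proof}
Let $X$ be the set of commutators of order dividing $n$, where $n$ will be replaced by a multiple finitely many times. The set $X$ is normal, symmetric and contains $1$. We use the formulas $[xy,z]=[x,z]^y[y,z]$ and $[x,yz]=[x,z][x,y]^z$.

By Baire's theorem $[\alpha h,\beta h']\in X$ for some $\alpha,\beta$ and all $h,h'$ in an open normal subgroup $H$. Then $[h,\beta h']\in X^2$ and $[h,h']\in X^4$. Similarly, for each $t$ in a transversal of $H$ there is an open normal subgroup $H_t$ such that $[t,u]\in X^2$ for $u\in H_t$. Let $H_1$ be the intersection of $H$ and all the $H_t$. Then $[x,u]\in X^6$ for all $x\in G$ and $u\in H_1$. Arrange that $[s',s]\in X$ for all $s,s'$ in a transversal of $H_1$. For $x=s'u'$ and $y=su$ with $u,u'\in H_1$ we get
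$[x,y]=[x,u]\bigl([s',s]^{u'}[u',s]\bigr)^u\in X^{13}$.
\end{proof}

For a group $H$ we write $\wt H$ for the Cartesian product of countably many copies of $H$, and we embed $H$ in $\wt H$ diagonally. If $K\leq\wt H$ is finitely generated and $W$ is open and normal in $H$, then $K\cap\wt W$ is open in $K$, since a Cartesian power of a finite group is locally finite.

\begin{lem}\label{power}
Let $G\in\T$, with $D(G)$ locally finite and $\pi(G')$ finite, and suppose that $G$ does not have property {\rm(U)}. Then every finite subset $F$ of $D(G)$ is contained in an infinite finitely generated subgroup $K$ of $\wt{G'}$ that has no infinite virtually abelian quotient.
\end{lem}
\begin{proof}
By Baire's theorem there are an open normal subgroup $W$ of $G'$ and elements $\alpha_j,\beta_j$ $(j=1,2,3)$ such that the three commutators $[a_j,b_j]$ generate a subgroup of bounded order whenever $a_j\in\alpha_jW$ and $b_j\in\beta_jW$. Let $T$ be a transversal of $W$ in $G'$. For each $t\in T$ there are $u_t\in W$, an integer $n_t\geq1$ and an open normal subgroup $W_t\leq W$ of $G'$ such that $[t,u_tw]^{n_t}=1$ for all $w\in W_t$. By density we may take all the elements $\alpha_j,\beta_j,t,u_t$ in $D(G)$.

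As (U) fails, there are $k$, $n$ and a sequence of $k$-tuples of elements of order dividing $n$ in $D(G)$, generating subgroups whose orders tend to infinity. We may assume that the sequence is constant modulo $W$. It defines $k$ elements of $\wt{G'}$. Let $K$ be generated by these elements, by $F$, and by all the $\alpha_j,\beta_j,t,u_t$. Then $K$ is infinite, it is generated by elements of finite order, and $K=T(K\cap\wt W)$.

Suppose that $K$ has an infinite virtually abelian quotient. Since $\pi(K)$ is finite, it has a quotient $\ol K$ with an open normal subgroup $V\cong\mathbb Z_p^r$, where $r\geq1$. We may assume that $V$ lies in the image of every $K\cap\wt{W_t}$. Let $\ol W$ be the image of $K\cap\wt W$, and keep the same names for the images of elements.

We claim that $\ol W$ centralizes $V$. Put $V_1=[V,\ol W]$ and $Y=V_1\otimes\mathbb Q$. Choose $a_j\in\alpha_j\ol W$ and $b_j\in\beta_j\ol W$. The commutators $c_j=[a_j,b_j]$ generate a finite group $A$. For any $v_j\in V_1$, the commutators $[a_j,b_jv_j]$ also generate a finite group, which is a complement to $V_1$ in $AV_1$. Since $H^1(A,Y)=0$, by (\ref{fox}) there is $y\in Y$ with $y(1-c_j)=v_j(1-a_j^{b_j})$ for $j=1,2,3$. As the $v_j$ are arbitrary, we obtain
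\[\sum_{j=1}^3\rk_Y(a_j-1)\leq\dim Y.\]
Now $\ol K$ acts on $Y$ through a finite group, with character $\chi$ say, and $\ol W$ has no non-zero fixed vector. So $\chi$ has average $0$ on each coset of $\ol W$. Since $2\rk_Y(g-1)\geq\dim Y-\operatorname{Re}\chi(g)$, we can choose each $a_j$ with $2\rk_Y(a_j-1)\geq\dim Y$. Hence $Y=0$, as claimed.

For $t\in T$ and $v\in V$ we now have $[t,u_tv]=[t,v][t,u_t]$, where $[t,u_t]\in\ol W$ centralizes $V$. Taking $n_t$-th powers gives $[t,v]=1$. Thus $V$ is central in $\ol K$. As $\ol K$ is generated by finitely many elements of finite order, it is finite by Schur's theorem, a contradiction.
\end{proof}

\section{Pro-$p$ groups}\label{prop}
Let $m$ be a power of $p$ and put $n=5^{2m}$. Take variables $a_1,b_1,\dots,a_{n+1},b_{n+1}$ and write $c_i=[a_i,b_i]$. Let $E_m$ be the finite set of words consisting of $c_{n+1}$ and all
\[gc_ig^{-1},\qquad g[a_i,a_j]g^{-1}\qquad(1\leq i,j\leq n),\]
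where $g$ is a product of at most $n$ of the letters $a_1,\dots,a_n$, repetitions being allowed. All values of these words are commutators.

\begin{prop}\label{key}
Let $K$ be a finitely generated just-infinite pro-$p$ group, $W$ an open normal subgroup, and $\Omega\subseteq K^{2n+2}$ a product of cosets of $W$. Suppose that $c_i(\omega)^m=1$ for all $\omega\in\Omega$ and $i\leq n$, and that the values of $E_m$ at $\omega$ generate a subgroup of bounded order as $\omega$ ranges over $\Omega$. Then $K$ is virtually abelian.
\end{prop}

The proof occupies the next four lemmas, in which we assume that $K$ is not virtually abelian. Then $K$ is not soluble, and every open normal subgroup has trivial centralizer. By (B), $K$ is not analytic. By a \emph{section} we mean in this proof an elementary abelian group $B=M/N$, where $N\leq M\leq W$ are open normal subgroups of $K$.

\begin{lem}\label{faithful}
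An element of $K$ that acts trivially on all sections is trivial.
\end{lem}
\begin{proof}
Otherwise some open normal subgroup $S\leq W$ acts trivially on all sections, in particular on $S_{(2)}/S_{(4)}$. Then $L_p(S)$ has class at most $2$, and $K$ is analytic by (A).
\end{proof}

Let $\Gamma$ be the abstract group of functions $\Omega\to K$ generated, under pointwise multiplication, by the coordinate functions $a_i,b_i$ and the constants. Formulas involving the action of members of $\Gamma$ on a section are understood to hold at each point of $\Omega$. Multiplying a coordinate by an element of $W$ does not leave $\Omega$, so relations in $\Gamma$ can be differentiated on sections. In particular, if $g,h\in\Gamma$ commute and $x$ is a coordinate, then
\begin{equation}\label{commute}
(\partial_xg)(h-1)=(\partial_xh)(g-1)
\end{equation}
on every section $B$. For $i\leq n$ put
\[U_i=B(a_i-1)+B(c_i-1)=B(a_ic_i-1)+B(c_i-1).\]
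This subspace depends on $B$ and on the $a_i$- and $b_i$-coordinates of the point. From (\ref{commute}) and (\ref{fox}) we obtain
\begin{align}
U_i(h-1)&\leq B(c_i-1)\leq U_i &&\text{if $h$ commutes with $c_i$},\label{one}\\
B(h-1)&\leq B(a_i-1)\leq U_i &&\text{if $h$ commutes with $a_i$}.\label{two}
\end{align}
Let $N_i$ be the set of $W$-valued $h\in\Gamma$ such that $h$ commutes with $c_i$ and $B(h-1)\leq U_i$ for every section $B$. It is a subgroup of $\Gamma$.

\begin{lem}\label{nilp}
Each $N_i$ is nilpotent of class less than $2m$.
\end{lem}
\begin{proof}
For $h,h'\in N_i$, by (\ref{one}) the operator $(h-1)(h'-1)$ maps $B$ into $B(c_i-1)$. It therefore maps $B(c_i-1)^j$ into $B(c_i-1)^{j+1}$. Since $(c_i-1)^m=0$ on $B$, any product of $2m$ operators $h-1$ vanishes. Thus $\gamma_{2m}(N_i)$ acts trivially on all sections, and Lemma \ref{faithful} applies.
\end{proof}

\begin{lem}\label{nontrivial}
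$N_1\cap\dots\cap N_n\neq1$.
\end{lem}
\begin{proof}
Let $\alpha W$ and $\beta W$ be the last two factors of $\Omega$. The commutators $[\alpha w,\beta w']$ with $w,w'\in W$ generate a subgroup normalized by $W$. By the formulas in the proof of Lemma \ref{thirteen}, this subgroup contains $W'$, so its centralizer in $K$ is trivial. In particular $c_{n+1}\neq1$ in $\Gamma$.

The subgroup of $\Gamma$ generated by $E_m$ is a finitely generated subgroup of a product of $p$-groups of bounded order. It is therefore a non-trivial finite $p$-group. Choose $z\neq1$ in its centre. Let $z'$ be obtained from $z$ by substituting $a_{n+1}w$ and $b_{n+1}w'$ for $a_{n+1}$ and $b_{n+1}$, where $w,w'\in W$. Then $z'$ commutes with $[a_{n+1}w,b_{n+1}w']$. By the first paragraph, $z'\neq z$ for some choice of $w,w'$. So $z_0=z^{-1}z'$ is non-trivial, is $W$-valued, and commutes with all members of $E_m\setminus\{c_{n+1}\}$.

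Let $C$ be the group of $W$-valued members of $\Gamma$ that commute with all $c_i$ and all $[a_i,a_j]$, where $i,j\leq n$. Then $z_0^g\in C$ whenever $g$ is a product of at most $n$ of the letters $a_1,\dots,a_n$. Since $a_ia_j=a_ja_i[a_i,a_j]$, it follows that $z_0^g$ does not depend on the order of the letters in $g$. For $k=1,\dots,n$ define
\[z_k=\begin{cases}[z_{k-1},a_k]&\text{if this commutator is non-trivial},\\ z_{k-1}&\text{otherwise}.\end{cases}\]
Then $z_n\neq1$, and $z_k$ lies in the subgroup generated by the $z_0^g$ with $g$ of length at most $k$.

Fix $k$. The element $z_n$ lies in the subgroup generated by the $z_k^g$ with $g$ of length at most $n-k$. So it suffices to show that each such $z_k^g$ belongs to $N_k$. Put $h=z_{k-1}^g$. Then $h$ and $h^{a_k}=z_{k-1}^{a_kg}$ lie in $C$. If $z_k=z_{k-1}$, then $z_k^g=h$ commutes with $a_k$, and we use (\ref{two}). Otherwise
\[z_k^g=[h,a_k]=(a_k^{-1})^h\,a_k\in C.\]
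By (\ref{one}) the subspace $U_k$ is $h$-invariant. Hence both $(a_k^{-1})^h-1$ and $a_k-1$ map $B$ into $U_k$, and so does $z_k^g-1$.
\end{proof}

For a non-empty $\Lambda\subseteq\{1,\dots,n\}$ put $N_\Lambda=\bigcap_{i\in\Lambda}N_i$. By Lemmas \ref{nilp} and \ref{nontrivial}, the class of $N_\Lambda$ lies between $1$ and $2m-1$. Start with $\Lambda=\{1,\dots,n\}$ and divide $\Lambda$ into five equal parts. If one of the parts gives a larger class than $\Lambda$, replace $\Lambda$ by that part and repeat. Since $n=5^{2m}$, we arrive at a disjoint union $\Lambda=\Lambda_1\cup\dots\cup\Lambda_5$ for which $N_\Lambda$ and all the $N_{\Lambda_s}$ have the same class $\ell$. The groups
\[A_s=\gamma_\ell(N_{\Lambda_s})\qquad(s=1,\dots,5)\]
are abelian, and each contains $\gamma_\ell(N_\Lambda)\neq1$. Fix $1\neq z\in A_1\cap\dots\cap A_5$.

\begin{lem}\label{sandwich}
Let $B$ be a section, $v\in B$ and $x\in W$. Let $J$ be the two-sided ideal of $\mathbb F_p[K]$ generated by $x-1$. Then, at every point of $\Omega$,
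\[v(z-1)^2=0\qquad\text{and}\qquad v(z-1)(x-1)(z-1)\in vJ^4.\]
\end{lem}
\begin{proof}
For $y\in W$ we define automorphisms $\rho_0^y,\dots,\rho_5^y$ of $\Gamma$. For $1\leq t\leq5$, the function $\rho_t^yh$ is obtained from $h$ by substituting $a_i^y,b_i^y$ for $a_i,b_i$ for all $i\in\Lambda_t$. Further, $(\rho_0^yh)(\omega)=h(\omega^*)^y$, where $\omega^*$ is obtained from $\omega$ by conjugating by $y^{-1}$ the coordinates with index in $\Lambda$. The maps $\rho_1^y,\dots,\rho_5^y$ commute, and
\[\rho_0^y\rho_1^y\cdots\rho_5^y\,h=h^y.\]
If $s\neq t$, then $\rho_t^y$ fixes $a_i$ and $b_i$ for $i\in\Lambda_s$. It therefore preserves $N_i$; for $t=0$ note that $U_i(\omega^*)y=U_i(\omega)$. Thus $\rho_t^y$ preserves $A_s$ whenever $s\neq t$.

Write $B=M/N$. The same formulas define an action of the $\rho_t^y$ on the additive group of functions $\Omega\to B$. Let $\V_s$ be the image in this group of the $M$-valued members of $A_s$. It is preserved by $\rho_t^y$ for $t\neq s$. Since $A_s$ is abelian and contains $z$, we have
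\begin{equation}\label{kill}
\V_s(z-1)=0.
\end{equation}

Lift $v$ to $M$, and for $0\leq t\leq5$ let $f_t:\Omega\to B$ be the image of $z^{-1}\cdot\rho_t^vz$. Then $f_t\in\V_s$ for all $s\neq t$. Conjugating a coordinate $a$ by $v$ multiplies it by $v(1-a)$. Hence for $t\geq1$ we have $f_t=\sum_av(1-a)\partial_az$, summed over the coordinates $a$ with index in $\Lambda_t$, while
\[f_0=v(1-z)-(f_1+\dots+f_5).\]
So $v(1-z)=f_0+\dots+f_5$, and (\ref{kill}) gives $v(z-1)^2=0$. We also see that $f_t=vr_t$ with $r_t\in\mathbb Z[\Gamma]$.

Put $\Delta_T=\prod_{s\in T}(\rho_s^x-1)$ for $T\subseteq\{1,\dots,5\}$. Then
\[f_t\,x=\sum_T\rho_0^x\Delta_Tf_t.\]
If some $s\in\{1,\dots,5\}$ lies outside $T\cup\{t\}$, then the summand belongs to $\V_s$ and is annihilated by $z-1$. For all other summands $|T|\geq4$.

We claim that $\Delta_Tf_t$ takes its values in $vJ^{|T|}$. Consider a word occurring in $r_t$. For $s\in T$, insert $x_s^{-1}$ and $x_s$ on the two sides of each letter with index in $\Lambda_s$. Applying $\Delta_T$ means taking the alternating sum over all choices $x_s\in\{1,x\}$. Write $x_s^{\pm1}=1+(x_s^{\pm1}-1)$ and expand. Every term that does not involve all the $x_s$ cancels, and the other terms contain at least $|T|$ factors $x^{\pm1}-1$. This proves the claim.

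Summing over $t$ gives $v(z-1)x(z-1)\in vJ^4$. Subtracting $v(z-1)^2=0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Choose $\omega$ with $e=z(\omega)\neq1$, and let $S$ be the normal closure of $e$ in $K$. Then $S$ is open and $S\leq W$. So $L=L_p(S)$ is generated by the images $e_1,\dots,e_d$ in $S/S_{(2)}$ of finitely many conjugates of $e$.

Let $B$ be a section. Put $B_0=B$ and $B_{j+1}=[B_j,S]$. These are $K$-submodules, and $B_j(x-1)\leq B_{j+i}$ for $x\in S_{(i)}$. The space $\mathcal B=\bigoplus B_j/B_{j+1}$ is an $L$-module, on which $xS_{(i+1)}$ acts as the map of degree $i$ induced by $x-1$. By Lemma \ref{sandwich}, $B(e-1)^2=0$, and for $x\in S_{(i)}$ we have
\[B_j(e-1)(x-1)(e-1)\leq B_{j+4i}\leq B_{j+i+3}.\]
The same holds for the conjugates of $e$. Let $L^*$ be the image of $L$ in $\End\mathcal B$, and let $E$ be the image of any $e_k$. We have shown that
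\[E^2=0\qquad\text{and}\qquad EXE=0\quad\text{for all }X\in L^*.\]

It follows that $E$ is a sandwich in the semidirect sum of $L^*$ and the abelian ideal $\mathcal B$. Indeed, for $X,Y\in L^*$ we get $[X,E,E]=0$ and
\[[X,E,Y,E]=[[X,E],[Y,E]]=-E[X,Y]E=0,\]
and the brackets involving elements of $\mathcal B$ vanish because $E^2=EYE=[X,E]E=0$. Every element of $\mathcal B$ is a sandwich as well. By (D) there is $\kappa$, depending only on $d$ and $p$, such that every product of $\kappa$ of the $e_k$ annihilates $\mathcal B$. Hence $B_\kappa=B_{\kappa+1}$, and so $B_\kappa=0$.

Thus $\gamma_\kappa(S)$ acts trivially on all sections. By Lemma \ref{faithful} the open subgroup $S$ is nilpotent, a contradiction.
\end{proof}

\begin{prop}\label{pcase}
Every pro-$p$ group $G\in\T$ has property {\rm(U)}. In particular, it satisfies a law $[x,y]^q=1$ with $q$ a power of $p$.
\end{prop}
\begin{proof}
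By Baire's theorem there is a non-empty open set $O\subseteq G'\times G'$ on which $[x,y]^m=1$, where $m$ is a power of $p$. Let $n=5^{2m}$. By Lemma \ref{lfp} and Baire's theorem, $O^{n+1}$ contains a product of cosets of an open normal subgroup $W$ of $G'$ on which the values of $E_m$ generate subgroups of bounded order. Let $F\subseteq D(G)$ be a set of representatives of these cosets.

If (U) fails, take $K\supseteq F$ as in Lemma \ref{power}. The hypotheses of Proposition \ref{key} on the $c_i$ and on $E_m$ hold on the corresponding cosets of $K\cap\wt W$, since they hold in each coordinate. They pass to a just-infinite quotient of $K$, which is therefore virtually abelian. This contradicts the choice of $K$. The last assertion follows from Lemma \ref{thirteen}.
\end{proof}

\section{Length parameters}\label{length}
By Proposition \ref{pcase}, the Sylow subgroups of a group in $\T$ satisfy laws $[x,y]^q=1$. We now deduce that the group has a finite series with pronilpotent or semisimple factors.

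Let a finite $p$-group $P$ act on a vector space $V$ of characteristic $p$. Call a normal subgroup $R$ of $P$ \emph{rigid} on $V$ if, whenever a $P$-section of $V$ is a direct sum of non-zero subspaces permuted by $P$, the group $R$ fixes each of these subspaces. If $p$ is odd and $[V,R,R]=0$, then $R$ is rigid, since an element that moves a summand has a Jordan block of size at least $p$.

\begin{lem}\label{gain}
Let $P$ be a finite $p$-group satisfying $[x,y]^q=1$, where $q\geq p$ is a power of $p$. Let $R$ be generated by all $[x,y]^{q/p}$. Then $R$ is rigid on every elementary abelian normal section of $P$, and remains so after extension of scalars.
\end{lem}
\begin{proof}
Let $\bigoplus X_\delta$ be a decomposition as in the definition, and suppose that $c=[a,b]$ has a cycle of length $q$ through $\delta$. Put $H=\langle a,b\rangle$. Since $c\in\Phi(H)$, the group $\langle c\rangle$ is not transitive on the $H$-orbit of $\delta$. Choose $g\in H$ taking $\delta$ out of its $c$-cycle. For $0\neq v\in X_\delta$ we then have $v(g-1)(1+c+\dots+c^{q-1})\neq0$, contrary to Lemma \ref{norm}.
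\end{proof}

The next result is a special case of a theorem in \cite{flp}.

\begin{lem}\label{nonsol}
If a Sylow $2$-subgroup of a finite group $G$ satisfies $[x,y]^q=1$, where $q$ is a power of $2$, then $G$ has a normal series of $q$-bounded length with soluble or semisimple factors.
\end{lem}
\begin{proof}
We may assume that the soluble radical is trivial. Let $S_1\times\dots\times S_k$ be the socle and $N$ the kernel of the action of $G$ on the simple factors. By Schreier's conjecture $N$ is soluble modulo the socle. A Sylow $2$-subgroup $P$ permutes the groups $P_i=P\cap S_i$, which are non-trivial by \cite{ft}. If $q=1$, then $P\leq N$ and $G/N$ is soluble. Otherwise Lemma \ref{gain}, applied to $\bigoplus P_i/\Phi(P_i)$, shows that $PN/N$ satisfies $[x,y]^{q/2}=1$, and we use induction.
\end{proof}

In the next two lemmas $p$ is odd. They are of Hall--Higman type; compare \cite{hh,ha}.

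\begin{lem}\label{primitive}
Let $H$ be a finite soluble primitive linear group on a space $V$ over $\ol{\mathbb F}_p$. Let $P\leq H$ be a $p$-subgroup, and let $R\trianglelefteq P$ be rigid on $V$. Then $R$ is abelian. If $[V,R,R]=0$, then $R\leq Z(P)$.
\end{lem}
\begin{proof}
Let $F$ be the Fitting subgroup of $H$ and $Z=Z(F)$. Then $F$ is a $p'$-group, $Z$ consists of scalars, and $F/Z$ is abelian of squarefree exponent, with a non-degenerate alternating form given by commutation \cite[Section 1]{mw}. The group $P$ acts faithfully and completely reducibly on $F/Z$. So it suffices to prove the assertions for the action on an irreducible $P$-submodule $M$ of $F/Z$.

If $M$ is totally isotropic, then its preimage in $F$ is abelian. The group $R$ fixes every weight space of this preimage in $V$, so $R$ centralizes $M$.

Otherwise $M$ is non-degenerate. Write $M=M_1\perp\dots\perp M_t$, with the $M_i$ permuted by $P$ and $t$ maximal. The group $P$ is transitive on the summands, and the stabilizer $P_1$ of $M_1$ is irreducible on $M_1$. We claim that it induces a cyclic group there. If not, then as $p$ is odd the induced group has a normal subgroup $Y\cong C_p\times C_p$. The fixed spaces of the subgroups of order $p$ of $Y$ decompose $M_1$ orthogonally into at least two non-zero parts, contrary to the maximality of $t$. This proves the claim, and we may assume that $t\geq2$.

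The preimages of the $M_i$ span pairwise commuting full matrix algebras of degree at least $2$. Accordingly $V=\Theta_1\otimes\dots\otimes\Theta_t\otimes V'$. Each element of $P$ acts as a tensor product of linear maps, permuting the $\Theta_i$ as it permutes the $M_i$. The $p$-group $P_1$ acts projectively on $\Theta_1$, so it stabilizes subspaces $\Theta_1'<\Theta_1''$ of dimensions $1$ and $2$. Transport them by $P$ to the other $\Theta_i$. Put $V_0=\Theta_1'\otimes\dots\otimes\Theta_t'\otimes V'$, and obtain $V_i$ from $V_0$ by replacing $\Theta_i'$ with $\Theta_i''$. Then $P$ permutes the summands of the section $\bigoplus V_i/V_0$. By rigidity $R$ fixes every $M_i$, and hence acts on $M$ as an abelian group.

If $R$ acts non-trivially on $M$, then by normality it acts non-trivially on each $M_i$. So some $r\in R$ is non-trivial on both $M_1$ and $M_2$. This element is a tensor product of unipotent maps, at least two of them non-trivial. As $p$ is odd, it has a Jordan block of size at least $3$. Thus if $[V,R,R]=0$, then $R$ centralizes $M$.
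\end{proof}

\begin{lem}\label{plength}
Let $G$ be a finite soluble group whose Sylow $p$-subgroups satisfy $[x,y]^q=1$, where $q$ is a power of the odd prime $p$. Then the $p$-length of $G$ is at most $3\log_pq+1$.
\end{lem}
\begin{proof}
We first prove two facts. Let $H$ be a finite soluble group with $O_p(H)=1$, acting faithfully on a space $V$ over $\ol{\mathbb F}_p$. Let $R$ be a normal subgroup of a Sylow $p$-subgroup $P$ of $H$. Note that $H$ acts faithfully on the direct sum of the composition factors of $V$.

(a) \emph{If $R$ is rigid on $V$, then $R$ is abelian.} Write a composition factor as a direct sum of subspaces $V_i$ permuted by $H$, each primitive for its stabilizer. Then $R$ fixes each $V_i$. A section of $V_i$ for the stabilizer of $V_i$ in $P$ induces a $P$-section of $V$. So $R$ is rigid on $V_i$ with respect to that stabilizer. By Lemma \ref{primitive}, $R'$ acts trivially on every $V_i$, and so $R'=1$.

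(b) \emph{If $[V,R,R]=0$, then $R\leq O_{p',p}(H)$.} The assertion says that the normal closure of $R$ is $p$-nilpotent. By induction on $|H|$ we may assume that $V$ is irreducible and that $H$ is the normal closure of $R$. No conjugate of $R$ can move a block of imprimitivity, so $H$ is primitive. By Lemma \ref{primitive} we have $R\leq Z(P)$, and $Z(P)\leq O_{p',p}(H)$ by \cite[Lemma 1.2.3]{hh}.

Now put $G_0=G$ and $G_{i+1}=G_i/O_{p',p}(G_i)$. Then $O_p(G_{i+1})=1$, and $G_{i+1}$ acts faithfully on the Frattini quotient $V_i$ of $O_{p',p}(G_i)/O_{p'}(G_i)$. If $q=1$, the $p$-length is at most $1$. Otherwise let $R$ be generated by the elements $[x,y]^{q/p}$ of a Sylow $p$-subgroup of $G$. By Lemma \ref{gain} and (a), the image of $R$ in $G_1$ is an abelian normal subgroup of a Sylow $p$-subgroup. Hence $[V_1,R,R]=0$, and by (b) the image of $R$ in $G_3$ is trivial. So the Sylow $p$-subgroups of $G_3$ satisfy $[x,y]^{q/p}=1$, and induction applies.
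\end{proof}

The usual inverse limit argument (see \cite[Lemmas 2 and 3]{wi}) now shows that every $G\in\T$ has a finite characteristic series with prosoluble or semisimple factors. Moreover, a prosoluble group in $\T$ has finite $p$-length for each odd $p$. So, for any finite set $\pi$ of odd primes, it has a finite characteristic series each of whose factors is pro-$\pi'$ or pro-$p$ for some $p\in\pi$.

A semisimple group in $\T$ has finite exponent. Indeed, by Ore's conjecture \cite{lost} all its elements are commutators, and if the exponents of its simple factors were unbounded it would have an element of infinite order. This observation and the next lemma follow \cite{dms}.

\begin{lem}\label{primes}
If $G\in\T$ has a finite normal series with pronilpotent or semisimple factors, then $\pi(G')$ is finite.
\end{lem}
\begin{proof}
If $G$ is pronilpotent, then only finitely many of its Sylow subgroups are non-abelian. Otherwise a product of non-trivial commutators, one from each, would be a commutator of infinite order.

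In general, let $N$ be the last non-trivial term of the series. By induction $\sigma=\pi((G/N)')$ is finite. We are free to factor out normal subgroups that involve finitely many primes, so we may assume that $N$ is abelian. Each $[N,g]$ consists of commutators, and so has finite exponent. Thus the closed subgroups $C_G(N^{k!})$ form an increasing chain covering $G$. By Baire's theorem one of them equals $G$. Hence $[N,G]$ has finite exponent, and we may assume that $N$ is central. Now $G'$ is the direct product of a pro-$\sigma$ group and a central pro-$\sigma'$ group. Factoring out the former leaves a nilpotent group, to which the first paragraph applies.
\end{proof}

\begin{prop}\label{series}
If $G\in\T$, then $\pi(G')$ is finite, and $G'$ has a finite normal series each of whose factors is a pro-$p$ group for some prime $p$ or has finite exponent.
\end{prop}
\begin{proof}
By Lemma \ref{primes} and the remarks preceding it, it suffices to prove that a prosoluble group $G\in\T$ has finite Fitting height.

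Suppose first that $2\notin\pi(G)$. Choose cosets $\alpha W$ and $\beta W$ of an open normal subgroup on which $[x,y]^m=1$, with $m$ odd. Let $\pi$ be the set of primes dividing $m|G:W|$. It suffices to show that a pro-$\pi'$ factor $Q$ of a characteristic series of $W$ has finite Fitting height, and we may assume that $Q$ is a normal subgroup of $G$. Choose $a\in\alpha W$ and $b\in\beta W$ in one Hall $\pi$-subgroup. Put $H=\langle a,b\rangle$ and $c=[a,b]$.

Let $B$ be a chief factor of a finite quotient of $G$, lying in the image of $Q$. The kernel of $1+c+\dots+c^{m-1}$ on $B$ is $[B,c]$. So Lemma \ref{norm} gives $[B,H]=[B,c]$, and hence $C_B(H)=C_B(c)$. As the action is coprime, it follows that $C_Q(H)=C_Q(c)$. For $x,y$ in this subgroup, $[ax,by]=c[x,y]$ has order dividing $m$, which forces $[x,y]=1$. Thus $C_Q(c)$ is abelian. By Thompson's theorem on coprime automorphisms \cite{th}, in the profinite form \cite[Proposition 7]{dms}, $Q$ has finite Fitting height.

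In the general case let $G_0$ be a Hall $2'$-subgroup. By the case just proved and Lemma \ref{primes}, the set $\pi=\pi(G_0')$ is finite. So $G$ has a finite normal series whose factors are pro-$p$ groups or pro-$\pi'$ groups. The latter have abelian Hall $2'$-subgroups, and therefore have Fitting height at most $3$ \cite[Lemma 6]{dms}.
\end{proof}

\section{Proof of the main theorem}

\begin{lem}\label{quotient}
If $G\in\T$, then every infinite finitely generated subgroup $K$ of $\wt{G'}$ has an infinite virtually abelian quotient.
\end{lem}
\begin{proof}
By Propositions \ref{series} and \ref{pcase}, $K$ has a finite normal series in which each factor has finite exponent or is a pro-$p$ group satisfying a law $[x,y]^q=1$. Let $M/N$ be the highest infinite factor. Then $M$ is open, and so is finitely generated. By \cite{z92}, $P=M/N$ does not have finite exponent. Thus $P$ is a pro-$p$ group in $\T$. If $P'$ were open in $P$, it would be generated by finitely many commutators, and so would be finite by Lemma \ref{lfp}. Hence $P/P'$ is infinite, and $K/M'N$ is the required quotient.
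\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{quotient} and \ref{virtab}, any finitely many commutators of $G$ generate a finite subgroup. So $D(G)$ is locally finite. By Proposition \ref{series}, $\pi(G')$ is finite. If $G$ did not have property (U), then Lemma \ref{power} would contradict Lemma \ref{quotient}. Hence $G$ has property (U), and the theorem follows from Lemma \ref{thirteen}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By the theorem of Nikolov and Segal \cite{ns}, every element of the derived subgroup of a $d$-generator profinite group is a product of a $d$-bounded number of commutators. Together with Theorem \ref{main}, this proves (1).

For (2), choose $n$ such that $X=\{x\in H\mid x^n=1\}$ has positive measure in $H$. By the Steinhaus--Weil theorem, $XX^{-1}$ contains an open subgroup of $H$. If $x,y\in X$, then $(xy^{-1})^n\in\langle x,y\rangle'$, so $xy^{-1}$ has bounded order by (1). Thus $H$ has finite exponent.
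\end{proof}

If $P$ is a Sylow subgroup of a profinite group $G$, then $P\cap G'$ is generated by commutators, by the Focal Subgroup Theorem \cite{grs}. Under the hypothesis of \cite{dms}, the Sylow subgroups of $G'$ are therefore periodic, and they have finite exponent by Corollary \ref{cor}(2). Since $\pi(G')$ is finite, $G'$ has finite exponent, as stated in the introduction.

\begin{proof}[Proof of Corollary \ref{equiv}]
If (2) fails, then a Cartesian product of finite $p$-groups satisfying $[x,y]^q=1$ has a non-periodic derived subgroup, so (1) fails.

Conversely, assume (2). Let $G\in\T$ and let $P$ be a Sylow subgroup of $G$. By Theorem \ref{main} and (2), $P'$ has finite exponent. The abelian group $(P\cap G')/P'$ is generated by images of commutators, which have bounded order. So every Sylow subgroup of $G'$ has finite exponent. Since $\pi(G')$ is finite, $G'$ has finite exponent.
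\end{proof}

\begin{thebibliography}{99}

\bibitem{bg} E. Breuillard and T. Gelander, A topological Tits alternative, Ann. of Math. (2) 166 (2007), 427--474.

\bibitem{dms} E. Detomi, M. Morigi and P. Shumyatsky, Commutators and pronilpotent subgroups in profinite groups, arXiv:1305.5351.

\bibitem{ddms} J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal, Analytic pro-$p$ groups, 2nd ed., Cambridge University Press, 1999.

\bibitem{ft} W. Feit and J. G. Thompson, Solvability of groups of odd order, Pacific J. Math. 13 (1963), 775--1029.

\bibitem{flp} F. Fumagalli, F. Leinen and O. Puglisi, An upper bound for the nonsolvable length of a finite group in terms of its shortest law, arXiv:2101.09119.

\bibitem{grs} A. L. Gilotti, L. Ribes and L. Serena, Fusion in profinite groups, Ann. Mat. Pura Appl. (4) 177 (1999), 349--362.

\bibitem{hh} P. Hall and G. Higman, On the $p$-length of $p$-soluble groups and reduction theorems for Burnside's problem, Proc. London Math. Soc. (3) 6 (1956), 1--42.

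\bibitem{ha} B. Hartley, Some theorems of Hall--Higman type for small primes, Proc. London Math. Soc. (3) 41 (1980), 340--362.

\bibitem{he} W. Herfort, Compact torsion groups and finite exponent, Arch. Math. 33 (1979), 404--410.

\bibitem{hr} E. Hewitt and K. A. Ross, Abstract harmonic analysis II, Springer, 1970.

\bibitem{ks} E. I. Khukhro and P. Shumyatsky, Words and pronilpotent subgroups in profinite groups, J. Aust. Math. Soc. 97 (2014), 343--364.

\bibitem{kz} A. I. Kostrikin and E. I. Zelmanov, A theorem on sandwich algebras, Proc. Steklov Inst. Math. 183 (1991), 121--126.

\bibitem{lost} M. W. Liebeck, E. A. O'Brien, A. Shalev and P. H. Tiep, The Ore conjecture, J. Eur. Math. Soc. 12 (2010), 939--1008.

\bibitem{mw} O. Manz and T. R. Wolf, Representations of solvable groups, Cambridge University Press, 1993.

\bibitem{ns} N. Nikolov and D. Segal, On finitely generated profinite groups, I: strong completeness and uniform bounds, Ann. of Math. (2) 165 (2007), 171--238.

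\bibitem{py} D. Peng and J. Yang, Finite exponent for periodic profinite groups, arXiv:2612.17142.

\bibitem{sh99} P. Shumyatsky, On groups with commutators of bounded order, Proc. Amer. Math. Soc. 127 (1999), 2583--2586.

\bibitem{sh01} P. Shumyatsky, On profinite groups in which commutators are Engel, J. Aust. Math. Soc. 70 (2001), 1--9.

\bibitem{th} J. G. Thompson, Automorphisms of solvable groups, J. Algebra 1 (1964), 259--267.

\bibitem{wi} J. S. Wilson, On the structure of compact torsion groups, Monatsh. Math. 96 (1983), 57--66.

\bibitem{wz} J. S. Wilson and E. I. Zelmanov, Identities for Lie algebras of pro-$p$ groups, J. Pure Appl. Algebra 81 (1992), 103--109.

\bibitem{z92} E. I. Zelmanov, On periodic compact groups, Israel J. Math. 77 (1992), 83--95.

\bibitem{z17} E. I. Zelmanov, Lie algebras and torsion groups with identity, J. Comb. Algebra 1 (2017), 289--340.

\end{thebibliography}

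\end{document}
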